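# The Mismatch Capacity on Fixed Alphabets: Uncomputability for One Noiseless Channel, and a Formula for Binary Outputs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the mismatch capacity cannot be determined even when the channel is fixed once and for all. There is a noiseless channel on a fixed finite alphabet with the following property. From any Turing machine one can compute an integer decoding metric and a rational $\delta>0$ such that the mismatch capacity is exactly $2$ bits if the machine halts, and at most $2-\delta$ bits otherwise. For this one channel, no algorithm approximates the capacity from the metric, no effectively listed family of converse bounds is always tight, and no single-letter formula exists, not even an ineffective one. The proof uses an antisymmetric metric that forces every nearly optimal codebook to encode a system of permutations of its coordinates. In the opposite direction, we determine the mismatch capacity of every channel with a binary output, for any finite input alphabet and any real additive metric.

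## I. Introduction

In mismatched decoding, the receiver maximizes a prescribed additive metric $q$, and the designer controls only the codebook. The central question is whether the resulting capacity $C_q(W)$ of a discrete memoryless channel (DMC) $W$ has a single-letter, or at least computable, characterization [1]–[3].

Constant-composition random coding achieves the LM rate [4], [5]. It can be improved by coding over product alphabets [1] and by multi-user constructions [6], [7]. A general multi-letter formula appears in [8]. Csiszár and Narayan [1] conjectured that the product-space LM rates converge to $C_q(W)$, and an analogue for stochastic decoders was recently proved in [9]. None of these expressions says how long a block must be to reach a given accuracy.

Converse results are scarcer. The capacity is known when both alphabets are binary [1], whereas a claimed solution for binary inputs was refuted in [10]; see also [11]. Asadi Kangarshahi and Guillén i Fàbregas [12] gave a general single-letter upper bound. Somekh-Baruch [13] tightened it through multicast transmission to an auxiliary receiver with a metric of its own, raised the question of improvement by block extensions, and developed the method further in [14]. One may hope that some refinement of these bounds eventually meets the achievable rates.

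Our main result (Theorem 2) shows that this fails already for a single noiseless channel. Fixing the channel matters. A single-letter formula may use auxiliary variables whose number and cardinalities depend on the alphabets in an arbitrary way, so undecidability for a family of growing alphabets would not exclude it. Here the only input is an integer matrix of fixed size.

Our second result (Theorem 1) shows that fixed alphabets can also be benign. With two output letters, the multicast bound of [13] is always tight, and the capacity is attained on two input letters. This extends the formula of [1] to arbitrary input alphabets. We are not aware of an earlier statement of it.

Related negative results concern channels with memory [15], network coding [16], and the reliability function of channels whose entries are given by programs [17]. Our source of undecidability is the theorem on subgroup tests of Bowen, Chapman, Lubotzky and Vidick [18], [19], which builds on $\mathrm{MIP}^*=\mathrm{RE}$ [20]. We also use the Friedgut–Kalai–Naor theorem [21] and the classical simulation of Turing machines by tilings [22]. The new ingredients are a metric that forces permutations to appear in a nonlinear codebook, and one fixed set of local rules that can run any subgroup test.

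Sections II and III give the notation and the setup. Section IV contains the results and their main proofs, and Section V lists what remains open. Two lemmas are proved in the Appendix.

## II. Notation

Logarithms are to base $2$. The Shannon capacity of $W$ is $C(W)$, and $D(p\|t)$ is the binary divergence. We write $[n]=\{1,\dots,n\}$ and $\iota=\sqrt{-1}$.

Permutations act on the right. For a word $w$ whose letters name permutations, $i\cdot w$ is obtained from $i$ by applying the letters from left to right. The empty word is $\emptyset$.

We use five functions on $\mathbb Z_4$:

| argument | 0 | 1 | 2 | 3 |
|---|---|---|---|---|
| $\omega$ | 0 | 1 | 0 | −1 |
| $\alpha$ | 0 | 1 | 0 | 1 |
| $\beta$ | 0 | 0 | 1 | 0 |
| $\nu=\alpha+\beta$ | 0 | 1 | 1 | 1 |
| $\chi=\alpha-\beta$ | 0 | 1 | −1 | 1 |

The function $\omega(a)=\operatorname{Im}\iota^a$ is odd, and the other four are even.

For $F:\mathbb Z_4^n\to\mathbb C$ and uniform $b$, let $\hat F(a)=\mathbb E[F(b)\iota^{-a\cdot b}]$. Let $L(F)=\sum_{v=1}^n|\hat F(e_v)|^2$, where $e_v$ is the $v$-th unit vector.

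## III. Problem Setup

Let $W$ be a DMC from $\mathcal X$ to $\mathcal Y$, and let $q:\mathcal X\times\mathcal Y\to\mathbb R$. The decoder outputs the message whose codeword maximizes $\sum_i q(x_i,y_i)$, and ties count as errors. The mismatch capacity $C_q(W)$ is the supremum of the rates achievable with vanishing average error probability. Multiplying $q$ by a positive constant does not change it.

We recall the multicast bound [13, Theorem 1]. Let $\mathcal Z$ be finite and $\rho:\mathcal X\times\mathcal Z\to\mathbb R$. Suppose that $P_{YZ|X}$ has marginal $P_{Y|X}=W$, and that $P_{YZ|X}(y,z|x)>0$ only if $x$ maximizes $\rho(x',z)-q(x',y)$ over $x'$. Then
$$C_q(W)\le C(P_{Z|X}),\tag{1}$$
and above $C(P_{Z|X})$ the probability of correct decoding decays exponentially.

Let $I_{\mathcal X}$ denote the noiseless channel on $\mathcal X$. Suppose that $q(x',y)=-d(y,x')$, where $d(x,x)=0$. Call $A\subseteq\mathcal X^n$ *admissible* if
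$$d^n(\boldsymbol x,\boldsymbol x'):=\sum_{i=1}^n d(x_i,x'_i)>0$$
for all ordered pairs of distinct words in $A$. The correctly decoded words of any codebook form an admissible set. Admissible sets have zero error, and their products are admissible. Hence
$$C_q(I_{\mathcal X})=\sup\Big\{\tfrac1n\log|A| : n\ge1,\ A\subseteq\mathcal X^n\text{ admissible}\Big\}.\tag{2}$$

## IV. Main Results

We begin with the simpler, positive result.

### A. Channels with a Binary Output

Let $\mathcal Y=\{0,1\}$, $p(x)=W(1|x)$ and $\sigma(x)=q(x,1)-q(x,0)$. Call two inputs $x,x'$ *concordant* if
$$(p(x)-p(x'))(\sigma(x)-\sigma(x'))>0.$$

**Theorem 1.** *For every DMC with a binary output and every metric $q$,*
$$C_q(W)=\max_{x,x'\text{ concordant}}\ \min_{0\le t\le1}\ \max\big\{D(p(x)\|t),\,D(p(x')\|t)\big\},\tag{3}$$
*where an empty maximum is $0$. Above this rate the probability of correct decoding decays exponentially.*

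*Proof.* Let $U$ denote the right side of (3). The inner min–max is the Shannon capacity of $W$ restricted to $\{x,x'\}$. By the binary-input binary-output result of [1], it is achievable for a concordant pair. Thus $C_q(W)\ge U$.

For the converse, write $[l_x,u_x]=\{t:D(p(x)\|t)\le U\}$. This interval contains $p(x)$. If $\sigma(x)<\sigma(x')$, then $l_{x'}\le u_x$: either $p(x')\le p(x)$, or the pair is concordant and the two intervals meet. Therefore
$$t(x)=\max\{l_{x'}:x'=x\text{ or }\sigma(x')>\sigma(x)\}$$
lies in $[l_x,u_x]$. Moreover, $t(x)>t(x')$ implies $\sigma(x)\le\sigma(x')$.

The points $t(x)$ cut $[0,1)$ into intervals. Let $\mathcal Z$ be the set of these intervals, and let $Q(z)$ be the length of $z$. Given $X=x$ and $Y=1$, draw $Z$ from $Q$ conditioned on $z\subseteq[0,t(x))$. Given $X=x$ and $Y=0$, draw it from $Q$ conditioned on $z\subseteq[t(x),1)$. This is well defined because $D(p(x)\|t(x))<\infty$. We have
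$$D(P_{Z|X=x}\|Q)=D(p(x)\|t(x))\le U,$$
so $C(P_{Z|X})\le U$.

By the monotonicity of $t$, each $z$ has a threshold $\tau(z)$ such that $\sigma(x)\le\tau(z)$ if $z\subseteq[0,t(x))$, and $\sigma(x)\ge\tau(z)$ otherwise. Put
$$\rho(x,z)=q(x,0)+\min\{\sigma(x)-\tau(z),0\}.$$
With $s=\sigma(x')-\tau(z)$,
$$\rho(x',z)-q(x',y)=\min\{s,0\}-sy-\tau(z)y\le-\tau(z)y.$$
Equality holds at $x'=x$ whenever $P_{YZ|X}(y,z|x)>0$. Now apply (1). ∎

For example, take four inputs with $(p,\sigma)=(0,2),(0.6,3),(0.4,0),(1,1)$. The Shannon capacity is $1$ bit. The mismatch capacity is that of a Z-channel, $\log(1+0.6\cdot0.4^{2/3})\approx0.407$ bits.

### B. A Noiseless Channel with Uncomputable Mismatch Capacity

Let $\mathsf M_1,\mathsf M_2,\dots$ enumerate the Turing machines, each started on a blank tape.

**Theorem 2.** *There is a finite set $\mathcal X$, and an algorithm that maps $k$ to a metric $q_k:\mathcal X\times\mathcal X\to\mathbb Z$ and a rational $\delta_k>0$, such that*
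$$C_{q_k}(I_{\mathcal X})=2\ \text{ if }\mathsf M_k\text{ halts},\qquad C_{q_k}(I_{\mathcal X})\le2-\delta_k\ \text{ otherwise}.$$
*In particular, no algorithm approximates $C_q(I_{\mathcal X})$ to a requested accuracy from the integer matrix $q$.*

The following corollaries refer to this same channel.

**Corollary 1.** *Suppose that an algorithm, given an integer metric $q$, lists rational upper bounds on $C_q(I_{\mathcal X})$. Then for some integer metric, $C_q(I_{\mathcal X})<2$ while every listed bound is at least $2$.*

Corollary 1 covers (1) with all finite $\mathcal Z$, all $\rho$ and all block extensions. Indeed, the feasible pairs $(\rho,P_{YZ|X})$ form semialgebraic sets, whose algebraic points are dense and can be listed.

By a *single-letter formula* we mean any finite expression built from the entries of $q$, real constants, arithmetic, $\log$, $\exp$, comparisons, logical connectives, and quantifiers, suprema or infima over finitely many real variables. This includes all nested optimizations of entropies over auxiliary variables of bounded cardinality.

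**Corollary 2.** *No single-letter formula equals $C_q(I_{\mathcal X})$ for all metrics $q$.*

These statements are proved in Section IV-E from two lemmas, which we present next.

### C. Local Laws

Fix a finite set $S$ of *generators*, containing a distinguished generator $\mathsf g$. Fix a finite set of *colors*, some of which are called *marked*. Let $\mathcal W$ be the set of words over $S$ of length at most $4$, and let $M=|\mathcal W|$.

**Definition 1.** A *structure* is a nonempty finite set of sites, together with a permutation for each generator and a color $\lambda(i)$ for each site. A *view* $V$ consists of colors $\lambda_w(V)$ for $w\in\mathcal W$ and a set $E(V)\subseteq\mathcal W\times\mathcal W$. Site $i$ *realizes* $V$ if

- $\lambda(i\cdot w)=\lambda_w(V)$ for all $w\in\mathcal W$, and
- $i\cdot w=i\cdot w'$ for all $(w,w')\in E(V)$.

A *law* $\mathcal L$ is a nonempty set of views. Site $i$ is *$N$-regular* if it realizes a view in $\mathcal L$ and exactly one term of the sequence $i,\,i\cdot\mathsf g,\dots,i\cdot\mathsf g^{N-1}$ has a marked color.

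**Lemma 1.** *There are a law $\mathcal L$, a computable sequence of integers $2\le N_1<N_2<\cdots$ and a computable sequence of rationals $\epsilon_k>0$ with the following properties.*

1. *If $\mathsf M_k$ halts, then some structure has only $N_k$-regular sites.*
2. *Otherwise, in every structure at least a fraction $\epsilon_k$ of the sites are not $N_k$-regular.*

The lemma is proved in Appendix A. The law does not depend on $k$, which is what keeps the alphabet fixed.

### D. A Metric that Enforces a Law

Given a law $\mathcal L$, let
$$\mathcal X=\mathcal L\times\mathbb Z_4^{\mathcal W}.$$
A letter $x=(V,z)$ consists of a view and registers $z_w$. We call $z_\emptyset$ its *message register*. In the intended codebook, register $w$ at position $i$ repeats the message register at position $i\cdot w$.

For letters $x=(V,z)$ and $x'=(V',z')$, put $\Delta=z'-z$ and define
$$d_1=\sum_{w\in\mathcal W}[\omega(\Delta_\emptyset)-\omega(\Delta_w)],\qquad d_2=\sum_{w\in\mathcal W}[\nu(\Delta_\emptyset)-\nu(\Delta_w)].$$
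The antisymmetric term $d_1$ will force the registers to be copies.

Next, write $\langle w,w'\rangle=\chi(\Delta_w)\nu(\Delta_{w'})$ and consider three kinds of *checks*:

- a *color check* for each word $w$ and color $\lambda$, with value $1\{\lambda_w(V)=\lambda\}\langle w,w\rangle-1\{\lambda_\emptyset(V)=\lambda\}\langle\emptyset,\emptyset\rangle$;
- a *product check* for each $w$ and $s\in S$ with $ws\in\mathcal W$, with value $\langle w,ws\rangle-\langle\emptyset,s\rangle$;
- an *equality check* for each pair $(w,w')$, with value $1\{(w,w')\in E(V)\}(\langle w,w'\rangle-\langle w,w\rangle)$.

Number all the checks $j=1,2,\dots$, denote their values by $t_j$, and set
$$d_3=\sum_j(M+1)^jt_j,\qquad c_0=2\sum_j(M+1)^j.$$
The spacing of the marks is tested by
$$d_4=\chi(\Delta_\emptyset)\Big(1\{\lambda_\emptyset(V)\text{ marked}\}-\tfrac1N\Big)+\Big(1-\tfrac1N\Big)\Big[\alpha(\Delta_\emptyset)(1-\alpha(\Delta_{\mathsf g}))+\beta(\Delta_\emptyset)(1-\beta(\Delta_{\mathsf g}))\Big].$$
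Finally, let
$$d(x,x')=\begin{cases}d_1-1,&V\ne V',\\ d_1+K^{-2}\big(c_0d_2+d_3+K^{-1}d_4\big)+K^{-4}\nu(\Delta_\emptyset),&V=V',\end{cases}\tag{4}$$
and $q_{K,N}(x',y)=-d(y,x')$. Note that $d(x,x)=0$, and that $d_2,d_3,d_4$ are even in $\Delta$.

**Lemma 2.** *There is a constant $c_*$, depending only on $\mathcal L$, such that the following hold for every real $K\ge1$ and integer $N\ge2$, with $C=C_{q_{K,N}}(I_{\mathcal X})$.*

(a) *$C\le2$.*

(b) *If some structure has only $N$-regular sites, then $C=2$.*

(c) *If $C>2-K^{-8}$, then in some structure at most a fraction $c_*N^2/K$ of the sites are not $N$-regular.*

The proof uses the following consequence of [21], derived in Appendix B.

**Lemma 3.** *For every $z:\mathbb Z_4^n\to\mathbb Z_4$ there are $v\in[n]$ and $a\in\mathbb Z_4$ such that, for uniform $b$,*
$$\Pr[z(b)\ne b_v+a]\le c\,(1-L(\iota^z)),$$
*where $c$ is an absolute constant.*

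**Proof of Lemma 2(a).** If $\Delta_\emptyset=0$, then $d_4=0$ and $c_0d_2+d_3\le0$. Since $d_1$ is antisymmetric, $d(x,x')+d(x',x)\le0$ in this case. Hence distinct words of an admissible set have distinct sequences of message registers. So $|A|\le4^n$, and (2) gives the claim. ∎

**Proof of Lemma 2(b).** Let the sites be $[n]$, and let site $i$ realize $V_i\in\mathcal L$. To each $b\in\mathbb Z_4^n$ assign the codeword whose $i$-th letter is $(V_i,(b_{i\cdot w})_{w\in\mathcal W})$.

Consider two codewords whose messages differ by $u\ne0$. At site $i$ we have $\Delta_w=u_{i\cdot w}$. Each map $i\mapsto i\cdot w$ is a permutation, so $d_1$, $d_2$, every color check and every product check sum to zero over $i$. The equality checks vanish at each site.

Along each cycle of $\mathsf g$ the marks are exactly $N$ apart. Consider a maximal run along $\mathsf g$, of length $\ell$ and with $m$ marks, on which $u$ is odd or on which $u=2$. A run that fills a cycle contributes $0$ to $\sum_id_4$. For any other run,
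$$N(m-1)+1\le\ell\le Nm+N-1,$$
so its contribution $\pm(m-\ell/N)+1-1/N$ is nonnegative.

Thus $d^n\ge K^{-4}\sum_i\nu(u_i)>0$. The codebook is admissible and has rate $2$. ∎

**Proof of Lemma 2(c).** Below, $c$ denotes positive constants that depend only on $\mathcal L$ and may change from line to line. In particular $|d|\le c$. By (2) there is an admissible $A\subseteq\mathcal X^n$ with $|A|\ge4^n2^{-nK^{-8}}$.

*Step 1: Extending the codebook.* By the proof of (a), the message sequences of $A$ form a subset of $\mathbb Z_4^n$ of density at least $e^{-nK^{-8}}$. Let $\mu_0$ be the mean Hamming distance from a uniform $b$ to this subset. McDiarmid's inequality [23] bounds the density by $e^{-2\mu_0^2/n}$, so $\mu_0\le nK^{-4}$.

For each $b$, choose a codeword whose message sequence is nearest to $b$, and overwrite its message registers with $b$. Call the result $\boldsymbol x(b)$, with views $V_i(b)$ and registers $z_{i,w}(b)$. Any two codewords, equal or not, have $d^n\ge0$. Therefore every random pair $(b,b')$ with uniform marginals satisfies
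$$\mathbb E\,d^n(\boldsymbol x(b),\boldsymbol x(b'))\ge-cnK^{-4}.\tag{5}$$

*Step 2: The registers are copies.* Let $b$ be uniform. Independently, let $u$ have i.i.d. entries, equal to $1$ with probability $3/4$ and to $0$ otherwise. For any $F$,
$$\mathbb E\big[F(b+u)\overline{F(b)}\big]=\sum_a|\hat F(a)|^2\prod_v\theta_{a_v},\qquad\theta_j=\frac{1+3\iota^j}{4}.\tag{6}$$
The product has imaginary part $3/4$ when $a$ is a unit vector. For all other $a$ its imaginary part is at most $5/8$. Indeed, $|\theta_j|^2\le5/8$ for $j\ne0$, and $\theta_0,\theta_2,\theta_3$ have nonpositive imaginary parts. Taking $F=\iota^{z_{i,w}}$ gives
$$\mathbb E\,\omega\big(z_{i,w}(b+u)-z_{i,w}(b)\big)\le\tfrac34-\tfrac18\big(1-L(\iota^{z_{i,w}})\big).$$
Apply (5) to the pair $(b+u,b)$. Since $d\le d_1-1\{V\ne V'\}+cK^{-2}$ and $\mathbb E\,\omega(-u_i)=-3/4$, we obtain
$$\tfrac18\sum_{i,w}\big(1-L(\iota^{z_{i,w}})\big)+\sum_i\Pr[V_i(b)\ne V_i(b+u)]\le cnK^{-2}.\tag{7}$$

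Now apply (6) to the indicator of each event $\{V_i(b)=V\}$, whose probability we denote by $p_V$. Since $|\theta_j|<4/5$ for $j\ne0$,
$$\Pr[V_i(b)\ne V_i(b+u)]\ge\tfrac15\Big(1-\sum_Vp_V^2\Big)\ge\tfrac15\Big(1-\max_Vp_V\Big).$$
Together with (7) and Lemma 3, this yields fixed views $V_i\in\mathcal L$, maps $f_w:[n]\to[n]$ with $f_\emptyset$ the identity, and constants $a_{i,w}$, with the following property. For uniform $b$, the expected number of positions $i$ violating
$$V_i(b)=V_i\quad\text{and}\quad z_{i,w}(b)=b_{f_w(i)}+a_{i,w}\ \text{ for all }w$$
is at most $cnK^{-2}$.

Consequently, for every fixed $u\in\mathbb Z_4^n$, the words $\boldsymbol x(b)$ and $\boldsymbol x(b+u)$ both have view $V_i$ and have differences $\Delta_w=u_{f_w(i)}$, except at $cnK^{-2}$ positions on average. Let $D_j(u)$ be the sum over $i$ of $d_j$ evaluated at these views and differences.

*Step 3: Multiplicities.* Let $m(v)=|\{(i,w):f_w(i)=v\}|$, so that $\sum_vm(v)=Mn$. Let $T=\{v:m(v)>M\}$, and let $u$ be the indicator of $T$. Applying (5) to $(b,b+u)$ gives
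$$\sum_{v\in T}(m(v)-M)=-D_1(u)\le cnK^{-2}.$$
Hence $\sum_{v\in T}m(v)\le cnK^{-2}$ and $\sum_v|m(v)-M|\le cnK^{-2}$. The latter gives $|D_2(u)|\le cnK^{-2}$ for every $u$.

For arbitrary fixed $u$, add (5) for the pairs $(b,b+u)$ and $(b+u,b)$. The terms $d_1$ cancel exactly, and the penalty for unequal views is nonpositive. Dividing by $2K^{-2}$ and using Step 2, we get
$$D_3(u)+K^{-1}D_4(u)\ge-cnK^{-2}\qquad\text{for all }u\in\mathbb Z_4^n.\tag{8}$$

*Step 4: Most checks balance.* Summing check $j$ over the positions gives $\sum_{v,v'}\mu_j(v,v')\chi(u_v)\nu(u_{v'})$. Here $\mu_j(v,v')$ is the signed count of the terms $\langle w,w'\rangle$ of that check, over all positions $i$, with $(f_w(i),f_{w'}(i))=(v,v')$. Thus
$$D_3(u)=\sum_{v,v'}\mu(v,v')\chi(u_v)\nu(u_{v'}),\qquad\mu=\sum_j(M+1)^j\mu_j.$$

Call $v$ and $v'$ *neighbors* if both belong to $\{f_w(i):w\in\mathcal W\}$ for some $i$. Every point is its own neighbor, and $\mu(v,v')\ne0$ only for neighbors. A point outside $T$ has at most $M^2$ neighbors. Call $v$ *clean* if it has no neighbor in $T$, and *good* if it is clean and $\mu(v,\cdot)\equiv0$. By Step 3, at most $cnK^{-2}$ points are not clean.

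Let $v$ be clean but not good. We claim that $D_3(u)\le-1$ for some $u$ supported on $v$ and at most one neighbor.

- If $\mu(v,v)\ne0$, take $u$ supported on $v$, with $u_v\in\{1,2\}$ chosen according to the sign.
- Otherwise choose $v'\neq v$ with $\mu(v,v')\ne0$. The assignments $(u_v,u_{v'})=(1,1)$ and $(2,1)$ give integers that differ by $2\mu(v,v')$, so one of them is nonzero. Exchanging the values $1$ and $2$ reverses the sign of $D_3$, which proves the claim.

All these supports avoid $T$, so each contains neighbors of points of at most $c$ others. We may therefore select a fraction $1/c$ of them with no neighbors across different supports, and add the corresponding vectors $u$. Their contributions to $D_3$ add. Since (8) gives $D_3\ge-cn/K$, at most $cn/K$ points are not good.

*Step 5: Extracting a structure.* Color $v$ by $\lambda(v)=\lambda_\emptyset(V_v)$. If $v$ is good, then $|\mu_j(v,v')|\le M$ for all $j$ and $v'$. Divisibility by successive powers of $M+1$ then forces every $\mu_j(v,v')$ to vanish. This has three consequences for a good $v$.

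- *Color checks:* for each $w$, exactly one $i$ has $f_w(i)=v$, and it satisfies $\lambda_w(V_i)=\lambda(v)$.
- *Product checks:* if $f_w(i)=v$ and $ws\in\mathcal W$, then $f_{ws}(i)=f_s(v)$.
- *Equality checks:* if $f_w(i)=v$ and $(w,w')\in E(V_i)$, then $f_{w'}(i)=v$.

By the first consequence, $f_s$ is injective on the preimage of the good points. Extend it from there to a permutation of $[n]$, for each $s\in S$. This defines a structure.

Call a site $i$ *sound* if every $f_w(i)$ is good. By Steps 3 and 4, all but $cn/K$ sites are sound. For a sound site, induction on the length of $w$ gives $f_w(i)=i\cdot w$. Hence it realizes $V_i$.

*Step 6: The spacing of the marks.* For all but $cNn/K$ sites $i$, the set $P_i=\{i,i\cdot\mathsf g,\dots,i\cdot\mathsf g^{N-1}\}$ consists of sound sites. Suppose such an $i$ is not $N$-regular. Let $u$ be supported on $P_i$, equal there to $1$ if $P_i$ has no mark and to $2$ otherwise. Then $D_3(u)=0$, because the support is good. Also $D_4(u)\le-1/N$, as follows.

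- If the cycle of $i$ is longer than $N$, then $D_4(u)=-1/N$ when there is no mark. With $m\ge2$ marks, $D_4(u)=2-m-1/N$.
- If $P_i$ is a whole cycle, of length $\ell\le N$, then $D_4(u)=-\ell/N$ when there is no mark. With $m\ge1$ marks, $D_4(u)=\ell/N-m$, and $(\ell,m)\ne(N,1)$.

At least a fraction $1/(2N+1)$ of these sets $P_i$ can be chosen disjoint and nonadjacent along $\mathsf g$. Add their vectors $u$ and apply (8). It follows that there are at most $cN^2n/K$ such sites $i$, which proves (c). ∎

### E. Proofs of Theorem 2 and Its Corollaries

Take the law of Lemma 1, and the corresponding alphabet $\mathcal X$. Fix an integer upper bound on $c_*$, which is now an absolute constant, and compute an integer $K_k>c_*N_k^2/\epsilon_k$. Set
$$q_k=K_k^4N_k\,q_{K_k,N_k},\qquad\delta_k=K_k^{-8}.$$
By (4), $q_k$ is integer valued. If $\mathsf M_k$ halts, Lemmas 1 and 2(b) give capacity $2$. Otherwise, Lemmas 1 and 2(c) exclude a capacity above $2-\delta_k$. An approximation to within $\delta_k/3$ would therefore decide the halting problem. This proves Theorem 2.

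If Corollary 1 failed, then $\mathsf M_k$ would run forever exactly when some bound listed for $q_k$ is below $2$. The non-halting machines would be recursively enumerable, which is false.

For Corollary 2, note that (4) makes sense for real $K,N\ge1$. A single-letter formula would make the set
$$B=\{N\ge1:C_{q_{K,N}}(I_{\mathcal X})=2\text{ for all sufficiently large }K\}$$
definable in the real field with exponentiation. By Wilkie's theorem [24], every definable subset of $\mathbb R$ is a finite union of points and intervals. But Lemmas 1 and 2 show that $N_k\in B$ exactly when $\mathsf M_k$ halts. Since $N_k\to\infty$, either all but finitely many machines would halt, or all but finitely many would not. Both are false. ∎

## V. Conclusion

With two output letters, the mismatch capacity has a closed form, and the multicast bound attains it. On one fixed larger alphabet, even a noiseless channel admits neither a formula nor an algorithm. Exact characterizations must therefore be sought for restricted classes of channels and metrics.

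The alphabet in Theorem 2 is very large, and we do not know the least size that suffices. In particular, the binary-input problem remains open. The theorem concerns the capacity as a function of the metric, and it does not exhibit a single pair $(W,q)$ whose capacity is an uncomputable real number. It also does not settle the conjecture of [1], or the computability of the Shannon capacity of graphs.

## Appendix

### A. Proof of Lemma 1

A *clause system* is a finite list of disjunctions of statements "$w$ fixes $a$" and "$w$ moves $a$". Here $w$ is a word in finitely many permutations $P_1,P_2,\dots$ of a nonempty finite set $\Omega$, and $a\in\Omega$ is the point being tested. We use the following form of the result of [18], [19].

> From $k$ one can compute a clause system $\mathcal S_k$ and a rational $\gamma_k\in(0,1]$ with the following properties. If $\mathsf M_k$ halts, then for some $\Omega$ and some permutations, every point satisfies $\mathcal S_k$. Otherwise, for every $\Omega$ and all permutations, at least a fraction $\gamma_k$ of the points violate $\mathcal S_k$.

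Indeed, composing the reduction from tailored games to subgroup tests in [18] with the main theorem of [19] gives a subgroup test computable from $k$. It has a perfect finitely described strategy if $\mathsf M_k$ halts. Otherwise its sofic value is at most $1-\gamma_k$, with $\gamma_k$ computable. Passing all its challenges is a Boolean function of finitely many statements "$w$ fixes $a$", which we write in conjunctive normal form.

We may assume that no inverses occur. Replace each $P^{-1}$ by a new symbol $\bar P$, and add the clause "$P\bar P$ fixes $a$". This divides $\gamma_k$ by at most one plus the total length of the words.

*1) A universal machine.* Fix a deterministic one-tape machine $\mathsf U$, started at cell $0$ of a blank tape that is infinite to the right. Six of its states are called BEGIN, RESET, MULT, FIX, MOVE and CHECK. For $k=1,2,\dots$ in turn, $\mathsf U$ computes $\mathcal S_k$, enters BEGIN, and processes each clause as follows.

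- For each statement of the clause, it enters RESET.
- For each successive letter $P_x$ of the statement's word, it walks to cell $x$ and enters MULT there.
- It then enters FIX or MOVE, according to the type of the statement.
- After the last statement of the clause, it enters CHECK.

Each such visit lasts one step, and the six states are entered at no other times. Define $N_k$ so that the last CHECK of stage $k$ occurs at time $N_k-2$.

Let $x_y\le y$ be the head position at time $y$. Given permutations $P_0,P_1,\dots$, let $R_0$ be the identity. Let $R_{y+1}$ be the identity if the state at time $y$ is RESET, $R_yP_{x_y}$ if it is MULT, and $R_y$ otherwise. At a FIX or MOVE step, $R_y$ is the word of the current statement.

*2) The law.* The generators are $\mathsf e,\bar{\mathsf e},\mathsf n,\mathsf h,\mathsf g,\mathsf p,\mathsf r$. A color consists of

- flags Left, Bottom and Diag, and a layer in $\{0,1\}$;
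- a tape symbol, and either a state of $\mathsf U$ or "no head";
- two bits $\xi,\zeta$, and a shade in $\{1,2,3\}$.

A color is marked if it has layer $0$ and Left, or layer $1$ and Bottom. Site $i$ is a *top* site if $i\cdot\mathsf n$ has Bottom. The rules at a site $i$ are as follows.

**(R1)** $i\cdot\mathsf e\bar{\mathsf e}=i$, and $i\cdot ss'=i\cdot s's$ for $(s,s')=(\mathsf e,\mathsf n),(\mathsf h,\mathsf e),(\mathsf h,\mathsf n),(\mathsf p,\mathsf n)$.

**(R2)** The generators $\mathsf e$ and $\mathsf n$ preserve the layer. The generator $\mathsf h$ changes the layer and preserves Left and Bottom. In layer $0$, $i\cdot\mathsf g=i\cdot\mathsf e$. In layer $1$, $i\cdot\mathsf g=i\cdot\mathsf n$.

**(R3)** Left is preserved by $\mathsf n$, Bottom by $\mathsf e$ and $\mathsf p$, and Diag by $\mathsf{en}$ and $\mathsf p$. Any two of the three flags imply the third.

**(R4)** A Bottom site has a blank symbol. It carries the head, in the initial state, if it has Left, and no head otherwise. If $i$ is not a top site, the symbol and state at $i\cdot\mathsf n$ follow from those at $i\cdot\bar{\mathsf e},\,i,\,i\cdot\mathsf e$ by one step of $\mathsf U$. Here $i\cdot\bar{\mathsf e}$ is ignored if $i$ has Left, and $i\cdot\mathsf e$ is ignored if it has Left.

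**(R5)** Suppose that $i$ carries the head. If $i$ has Bottom, then $i\cdot\mathsf r=i$. If $i$ is a top site, then $\zeta=1$. If it is not a top site, let $\tau\in\{\mathsf n\bar{\mathsf e},\mathsf n,\mathsf{ne}\}$ be the move of the head, and require
$$i\cdot\tau\mathsf r=\begin{cases}i\cdot\tau&\text{in RESET},\\ i\cdot\mathsf{rp}\tau&\text{in MULT},\\ i\cdot\mathsf r\tau&\text{otherwise}.\end{cases}$$
In that case the bits $\xi',\zeta'$ at $i\cdot\tau$ equal the bits $\xi,\zeta$ at $i$, except as follows.

- In BEGIN, $\xi'=0$ and $\zeta'=1$.
- In FIX, $\xi'$ is arbitrary if $\xi=1$ or $i\cdot\mathsf r=i$, and is $0$ otherwise.
- In MOVE, $\xi'$ is arbitrary if $\xi=1$ or the shades of $i$ and $i\cdot\mathsf r$ differ, and is $0$ otherwise.
- In CHECK, $\xi'=0$ and $\zeta'=\xi\zeta$.

These rules involve only words of length at most $4$, and they never require two sites to be distinct. Hence they define a law in the sense of Definition 1.

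*3) The halting case.* Let $N=N_k$, and let permutations $P_x$ of $\Omega$ satisfy $\mathcal S_k$ at every point. Take $P_x$ to be the identity for unused $x$. The sites are $(a,x,y,l)\in\Omega\times\mathbb Z_N^2\times\{0,1\}$, with layer $l$.

Let $\mathsf e$ and $\mathsf n$ increment $x$ and $y$, let $\bar{\mathsf e}=\mathsf e^{-1}$, let $\mathsf h$ flip $l$, and define $\mathsf g$ by (R2). Let $\mathsf p$ apply $P_x$ to $a$. Let $\mathsf r$ apply $R_y$ to $a$ when $x=x_y$, and fix all other sites.

The flags Left, Bottom and Diag indicate $x=0$, $y=0$ and $x=y$. Row $y$ carries the configuration of $\mathsf U$ at time $y$. Choose shades that properly color each nontrivial cycle of $\mathsf r$. Start with $\xi=\zeta=0$, and set $\xi'=1$ in FIX and MOVE whenever this is allowed.

The BEGIN of stage $k$ erases the effect of the earlier stages on the bits, and every clause of stage $k$ holds. So $\zeta=1$ at the head in the top row, and all sites are $N$-regular.

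*4) The non-halting case.* Let $N=N_k$ and
$$\epsilon_k=\frac{\gamma_k}{2N^3\,15^{10N}}.$$
Suppose that a structure on $n$ sites has fewer than $\epsilon_kn$ sites that are not $N$-regular. Measure distance in the undirected graph of the seven generators. Call a site *safe* if all sites within distance $10N$ of it are $N$-regular. Fewer than $\gamma_kn/(2N^3)$ sites are unsafe.

Let $\Omega$ be the set of *corners*, the sites having both Left and Bottom. Write $a(x,y)=a\cdot\mathsf e^x\mathsf n^y$.

Near a safe site, (R1) and (R2) show that Left occurs with spacing exactly $N$ along $\mathsf e$, and Bottom with spacing exactly $N$ along $\mathsf n$, in both layers. So every safe site is $a(x,y)$ for some corner $a$ and some $0\le x,y<N$. Thus $|\Omega|\ge n/(2N^2)$, and less than a fraction $\gamma_k/N$ of the corners are unsafe.

Let $a$ be a safe corner, or a corner within distance $2N$ of one. By (R3), for $0\le x,y<N$, the site $a(x,y)$ has Left, Bottom or Diag exactly when $x=0$, $y=0$ or $x=y$, respectively. By (R4) and induction on $y$, row $y$ carries the configuration of $\mathsf U$ at time $y$.

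For a safe corner $a$, the site $a(x,0)\cdot\mathsf p$ has Bottom. It therefore equals $a'(x',0)$ for a nearby corner $a'$ and some $0\le x'<N$. Since $\mathsf p$ commutes with $\mathsf n$ and preserves Diag, we have $x'=x$. So
$$a(x,y)\cdot\mathsf p=a'(x,y)\qquad\text{for }0\le y<N.$$
The map $a\mapsto a'=a\cdot\mathsf e^x\mathsf p\,\mathsf e^{-x}$ is injective. Extend it from the safe corners to a permutation $P_x$ of $\Omega$, and define $R_y$ from these permutations.

Each $R_y$ is a permutation of $\Omega$. Hence, for more than a fraction $1-\gamma_k$ of the corners $a$, all the corners $a\cdot R_y$ with $0\le y<N$ are safe. For such an $a$, (R5) and induction give
$$a(x_y,y)\cdot\mathsf r=(a\cdot R_y)(x_y,y).$$
So $\mathsf r$ fixes the head site in row $y$ exactly when $R_y$ fixes $a$. During stage $k$, the bit $\xi$ can therefore become $1$ only through a statement of the current clause that is true at $a$.

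Since $\zeta=1$ at the head in the top row, $\xi=1$ at every CHECK of stage $k$. Thus $a$ satisfies $\mathcal S_k$. This holds for more than a fraction $1-\gamma_k$ of $\Omega$, contradicting the choice of $\gamma_k$. ∎

### B. Proof of Lemma 3

The Friedgut–Kalai–Naor theorem [21] states the following. If a $\pm1$-valued function of independent uniform signs is within squared $L^2$ distance $\epsilon$ of an affine function, then, outside an event of probability $O(\epsilon)$, it equals a constant, one of the signs, or the negative of one of the signs.

Let $F=\iota^z$ and $\epsilon=1-L(F)$. Write $(1+\iota)\iota^{b_v}=s_v+\iota s'_v$, where the $s_v,s'_v$ are independent uniform signs. Likewise write $(1+\iota)F=G+\iota G'$, with $G$ and $G'$ taking values $\pm1$.

The function $F$ is within squared distance $\epsilon$ of the span of the $\iota^{b_v}$. So $G$ and $G'$ are each within squared distance $2\epsilon$ of a linear function of the signs. By the theorem, $F$ agrees, outside an event of probability $O(\epsilon)$, with a function $\tilde F$ that takes values in the fourth roots of unity and depends on at most two coordinates. In particular, $1-L(\tilde F)=O(\epsilon)$.

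Up to renaming coordinates, there are finitely many such functions $\tilde F$. Hence $L(\tilde F)=1$ once $\epsilon$ is below an absolute constant. Then $\tilde F=\kappa\iota^{b_v}+\kappa'\iota^{b_{v'}}$ with $v\neq v'$, and $|\tilde F|\equiv1$ forces $\kappa\kappa'=0$. So $\tilde F$ has the form $\iota^{b_v+a}$. For larger $\epsilon$, the lemma holds by enlarging $c$. ∎
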